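\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\widetilde{\mathbb E}}
\newcommand{\fail}{\operatorname{fail}}
\newcommand{\ttt}{\mathsf t}
\newcommand{\fff}{\mathsf f}
\newcommand{\SKS}{\mathsf{SKS}}
\newcommand{\KS}{\mathsf{KS}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On the Size of Proofs with Limited Extension and Substitution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove two unconditional lower bounds for Frege systems with extension or substitution, over the connectives $\wedge$, $\vee$, $\to$, $\neg$. For random 3-CNFs with $n$ variables and $O(n)$ clauses, and for an explicit family: 1) refutations with $t$ extension variables have size at least $n^{2-o(1)}/(t+1)$; 2) refutations in which extensions, or substitutions, are nested to depth $d$ have size at least $n^{1+1/(2^{d+1}-1)-o(1)}$, however many of them are used. The explicit family attains all these exponents, so each of the two rules gives a strict infinite hierarchy.
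\end{abstract}

\maketitle

\section{Introduction}

\emph{Extension} lets a proof name a formula, and \emph{substitution} lets it reuse a theorem. How much these rules shorten Frege proofs is a central question of proof complexity. We answer two quantitative forms of it, for refutations of parity constraints, and the lower bounds hold for almost all sparse 3-CNFs as well:
\begin{itemize}
\item we determine the trade-off between size and the number of extension variables;
\item we determine the trade-off between size and the nesting depth of either rule.
\end{itemize}

Frege systems with extension and with substitution are polynomially equivalent \cite{CR79,KP89}. Bruscoli and Guglielmi \cite{BG09} showed that deep inference matches Frege systems, both with and without these rules. The gap between the two resulting classes is left open in their picture, and few lower bounds are known on either side of it. The classical quadratic bound for Frege systems \cite{Bus95,Kra95} adds up the sizes of the subformulae of a deeply nested tautology. For refutations of 3-CNFs it is only linear, and a superlinear bound for CNFs is listed as an open problem in \cite{dR21}. De Rezende, Engstr\"om, Ghannane and Risse \cite{dREGR26} have superpolynomial bounds for tree-like refutations whose lines are of restricted size. In the other direction, Uezato and Sonoda \cite{US26} show that every unsatisfiable 3-CNF has a Frege refutation of size $2^{o(n)}$.

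Our results are summarised in the following table, where
\[
\theta_d=1+\frac1{2^{d+1}-1},\qquad\text{so that}\qquad
\theta_0,\theta_1,\theta_2,\ldots=2,\tfrac43,\tfrac87,\ldots
\]
Refutations may be dag-like, and their lines may have any size and depth.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{l|c|c}
\text{system}&\text{lower bound}&\text{upper bound}\\\hline
\text{Frege + $t$ extension variables, $t\le n$}&n^{2-o(1)}/(t+1)&O(n^2/(t+1))\\
\text{Frege + extension of depth $d$}&n^{\theta_d-o(1)}&n^{\theta_d+o(1)}\\
\text{Frege + substitution of depth $d$}&n^{\theta_d-o(1)}&n^{\theta_d+o(1)}
\end{array}
\]
More precisely, we prove the following.
\begin{enumerate}
\item The lower bounds hold for every 3-CNF that needs degree $n^{1-o(1)}$ in the sum-of-squares system (Theorems~\ref{ThExt} and~\ref{ThSub}). This includes random 3-CNFs of constant density and an explicit family $H_h$.
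\item The upper bounds hold for $H_h$ (Theorem~\ref{ThUp}). So every further level of nesting gives a polynomial speedup, and on $H_h$ a single substitution step does the work of $n^{2/3-o(1)}$ extension variables.
\item The negations of the same 3-CNFs need proofs of size $n^{4-o(1)}$ in the deep-inference system $\SKS$, cut included (Theorem~\ref{ThSKS}).
\end{enumerate}
These separations are polynomial. They do not decide whether Frege systems polynomially simulate extension. They also require that equivalence and exclusive or are not primitive connectives, as is the case in \cite{BG09}.

The method is to give every subformula of a refutation an approximate truth value of low degree. This plan goes back to the evaluations used for bounded-depth Frege systems \cite{KPW95,PBI93}. Our truth values are acceptance probabilities of the quantum algorithms that evaluate a formula of size $L$ with about $\sqrt L$ queries \cite{FGG08,ACRSZ10,Rei11}. Such probabilities are known to be sums of squares of low degree \cite{BBCMW01,KLW15}, and these algorithms have been used for lower bounds on formula size \cite{Tal17}. The case $t=0$ is the counterpart for proofs of Khrapchenko's bound for parity \cite{Khr71}.

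Approximating the function computed by each line is not enough, because the conjunction of all the clauses is identically false and yet must come out true. We need the truth values to respect each connective under the pseudo-expectations of Grigoriev and Schoenebeck \cite{Gri01,Sch08}, and to keep doing so after conditioning. The second property is what lets us treat extension and substitution.

Section~\ref{SectPrel} fixes the definitions and the hard formulae. Section~\ref{SectEval} constructs the truth values. The lower bounds are in Section~\ref{SectLow}, the upper bounds in Section~\ref{SectUp}, and open problems in Section~\ref{SectOpen}.

\section{Preliminaries}\label{SectPrel}

\begin{definition}
\emph{Formulae} are built from the units $\ttt$ and $\fff$, variables and negated variables by binary $\wedge$ and $\vee$. The De Morgan dual of $\alpha$ is $\bar\alpha$. The \emph{size} $|\alpha|$ is the number of leaves of $\alpha$. The variables $x_1,\dots,x_n$ of the CNF under study are called \emph{atoms}, and a formula with no other variables is \emph{ground}. A \emph{substitution} replaces variables by formulae and their negations by the duals. A \emph{context} $\xi\{\ \}$ is a formula with a hole at one leaf.
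\end{definition}

\begin{definition}
A \emph{Frege system} is a finite, implicationally complete set of sound rules. A \emph{derivation} is a sequence of formulae, its \emph{lines}, each of which is a \emph{premiss} or follows from earlier lines by a substitution instance of a rule. Its \emph{size} is the sum of the sizes of its lines. A \emph{refutation} of a CNF $F$ is a derivation whose premisses are clauses of $F$ and whose last line is $\fff$ or $\bar F$, under any bracketing.
\end{definition}

In particular, a proof of the tautology $\bar F$ counts as a refutation.

\begin{remark}
Pushing negations to the leaves turns a derivation over $\wedge,\vee,\to,\neg$ into one of our kind, of the same size. We fix a Frege system, on which constants may depend. The lower bounds use only that the rules are sound and finite in number, so we add a few sound rules when convenient.
\end{remark}

\begin{definition}
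An \emph{extended refutation} has, besides clauses, premisses
\[
(\bar A_j\vee\beta_j)\wedge(\bar\beta_j\vee A_j),\qquad j=1,\dots,t.
\]
The \emph{extension variables} $A_j$ are distinct and are not atoms, and the \emph{definition} $\beta_j$ contains no $A_i$ with $i\ge j$. The \emph{depth} of $A_j$ is one more than the largest depth of a variable in $\beta_j$, all other variables and the units having depth $0$. The depth of the refutation is the largest depth of a variable.
\end{definition}

\begin{definition}
A \emph{substitution refutation} may infer $\alpha\sigma$, for any substitution $\sigma$, from an earlier line $\alpha$ that depends on no premiss. The \emph{depth} of a line is the largest number of such steps on a chain of inferences ending in it. The depth of the refutation is the largest depth of a line.
\end{definition}

The \emph{degree} of a function $\{0,1\}^n\to\mathbb R$ is that of its multilinear polynomial. All identities below are identities between functions on $\{0,1\}^n$.

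\begin{definition}
A \emph{pseudo-expectation of degree $D$} is a linear functional $\E$ on the functions of degree at most $2D$, such that $\E[1]=1$ and $\E[q^2]\ge0$ whenever $q$ has degree at most $D$. For $D\ge3$, it is a \emph{pseudo-model} of a 3-CNF $F$ if, for every clause, the indicator of the assignments falsifying that clause has value $0$.
\end{definition}

\begin{theorem}[Schoenebeck \cite{Sch08}]\label{ThSch}
For every $\Delta>0$ there is $c>0$ such that a random 3-CNF with $n$ variables and $\lceil\Delta n\rceil$ clauses has a pseudo-model of degree $cn$, with probability $1-o(1)$.
\end{theorem}

For $\Delta\ge6$ these CNFs are unsatisfiable with probability $1-o(1)$, since $2(7/8)^6<1$. Our explicit family consists of Tseitin formulae on the hypercube.

\begin{definition}
For a vertex $v\in\{0,1\}^h$ and $1\le i\le h$, let $x_{v,i}$ be an atom for the edge at $v$ in direction $i$. The two ends of an edge share their atom. With further atoms $c_{v,0},\dots,c_{v,h}$, consider the equations
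\[
c_{v,0}=0,\qquad c_{v,i}=c_{v,i-1}\oplus x_{v,i}\quad(1\le i\le h),\qquad c_{v,h}=[v=0].
\]
Let $K_v$ be the conjunction of the clauses expressing them, and let $H_h=\bigwedge_vK_v$. We bracket $H_h$ so that $K_{0u}$ and $K_{1u}$ are siblings and the tree above these pairs is that of $H_{h-1}$. For $h\ge1$, this 3-CNF has $n=\Theta(h2^h)$ atoms and $O(n)$ clauses.
\end{definition}

The next lemma is an instance of Grigoriev's construction \cite{Gri01}.

\begin{lemma}\label{LemCube}
For large $h$, $H_h$ has a pseudo-model of degree $2^{h-4}/h=\Omega(n/\log^2n)$.
\end{lemma}

\begin{proof}
Let $w=2^{h-4}$. For a set $Z$ of edges, let $\chi_Z=\prod_{e\in Z}(-1)^{x_e}$. In the hypercube, $|\partial U|\ge|U|$ whenever $|U|\le2^{h-1}$. So a cut $Z$ with $|Z|\le2w$ has a unique side $U$ with fewer than half of the vertices, and $|U|\le2w$. Put $s(Z)=(-1)^{[0\in U]}$. For $|Z|\le2w$, let $\E[\chi_Z]$ be $s(Z)$ if $Z$ is a cut, and $0$ otherwise.

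Call two sets of at most $w$ edges equivalent if their symmetric difference is a cut. If $Z$, $Z'$ and $Z_0$ are equivalent, then $s(Z\triangle Z')=s(Z\triangle Z_0)\,s(Z'\triangle Z_0)$, because $4w<2^{h-1}$. For $q=\sum_{|Z|\le w}q_Z\chi_Z$, choosing one $Z_0$ in each class gives
\[
\E[q^2]=\sum_{Z_0}\Bigl(\sum_{Z\sim Z_0}q_Z\,s(Z\triangle Z_0)\Bigr)^2\ge0.
\]
Now substitute $x_{v,1}\oplus\dots\oplus x_{v,i}$ for $c_{v,i}$. This multiplies degrees by at most $h$. Every equation at $v$ except the last then holds identically. The last fails with indicator $(1-(-1)^{[v=0]}\chi_{\partial\{v\}})/2$, whose value is $0$.
\end{proof}

We use quantum computation only through the following statement. It is the $O(\sqrt j)$-query algorithm for formula evaluation, repeated to reduce the error.

\begin{theorem}[Reichardt \cite{Rei11}]\label{ThRei}
Let $T$ be a formula in which each of $j$ variables occurs once, and let $0<\delta<1/2$. There are $m=O(\sqrt j\log(1/\delta))$, a finite-dimensional Hilbert space $\mathcal H_0\oplus\dots\oplus\mathcal H_j$, a unit vector $\zeta$, unitaries $V_1,\dots,V_m$ and complementary orthogonal projections $E_0,E_1$ with the following property. For $b\in\{0,1\}^j$, let $O_b$ fix $\mathcal H_0$ and multiply each other $\mathcal H_i$ by $(-1)^{b_i}$. Then $\zeta_b=V_mO_b\cdots V_1O_b\zeta$ satisfies $|E_{1-T(b)}\zeta_b|^2\le\delta$.
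\end{theorem}

\section{Formulae and Sums of Squares}\label{SectEval}

In this section we evaluate a formula of size $L$ in degree close to $\sqrt L$. Throughout, $N$ is a sufficiently large bound on the size of formulae, and
\[
k=2^{\lceil\sqrt{\log N\log\log N}\rceil}.
\]

\subsection{Tests and Evaluations}

\begin{definition}
A \emph{test of degree $a$} is a function $P$ such that both $P^{(1)}=P$ and $P^{(0)}=1-P$ are sums of squares of functions of degree at most $a$.
\end{definition}

Let $P_1,\dots,P_j$ be tests whose degrees add up to at most the degree of $\E$. The numbers
\[
\E\bigl[P_1^{(b_1)}\cdots P_j^{(b_j)}\bigr],\qquad b\in\{0,1\}^j,
\]
are nonnegative and add up to $1$. We read them as the joint law of random bits $p_1,\dots,p_j$. Omitting a test gives the marginal law, so the probability of an event does not depend on which other tests are listed. We may therefore use union bounds whenever the tests involved fit together within the degree. A test listed twice gives two separate bits.

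\begin{definition}
An \emph{$(a,\eps)$-evaluation} of a ground formula assigns a test $P_u$ of degree $a$ to each node $u$, subject to two conditions.
\begin{enumerate}
\item The test at a leaf is the truth function of that leaf.
\item If $u$ has connective $\circ$ and children $v,w$, then $\Pr[p_u\ne p_v\circ p_w]\le\eps$ under \emph{every} pseudo-expectation of degree at least $30ka$.
\end{enumerate}
\end{definition}

An evaluation restricts to subformulae and remains one when $a$ is increased. Replacing each $P_u$ by $1-P_u$ gives an evaluation of the dual formula.

\begin{lemma}\label{LemComp}
Let two ground formulae be obtained from $\alpha$ by replacing leaves with formulae. Take an $(a,\eps)$-evaluation of each, with bits $p_u$ and $p'_u$ at the nodes $u$ of $\alpha$. In degree at least $30ka$, the bits $p,p'$ at the root satisfy
\[
\Pr[p>p']\le\sum_{u\text{ a leaf of }\alpha}\Pr[p_u>p'_u]+2|\alpha|\eps.
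\]
In particular, for formulae of size at most $N$, we have $\Pr[p>p']\le2N\eps$ if the two formulae are equal, and also if they are $\xi\{\fff\}$ and $\xi\{\ttt\}$. Every test $P$ of such an evaluation satisfies $\E[P(1-P)]\le2N\eps$.
\end{lemma}

\begin{proof}
Let $u$ have children $v,w$, and consider the six bits at these nodes. The connective at $u$ is monotone, so
\[
\Pr[p_u>p'_u]\le\Pr[p_v>p'_v]+\Pr[p_w>p'_w]+2\eps.
\]
Induction gives the inequality. A leaf contributes $0$ if it carries the same literal or unit in both formulae, or $\fff$ in the first and $\ttt$ in the second. For the last claim, compare an evaluation with itself.
\end{proof}

\subsection{Composition}

The next lemma combines $j$ tests while multiplying the degree by only about $\sqrt j$. Checking the result takes a factor of about $j$, but this larger factor will be paid only once. The proof follows the hybrid argument of \cite{BBBV97}.

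\begin{lemma}\label{LemQ}
Let $T$, $j$, $\delta$ and $m$ be as in Theorem~\ref{ThRei}, and let $P_1,\dots,P_j$ be tests of degree $a$. There is a test $Q$ of degree $4ma$ with the following property. If $\E$ has degree at least $(j+4m)a$ and $\E[P_i(1-P_i)]\le\eta$ for all $i$, then the bit $q$ of $Q$ satisfies
\[
\Pr[q\ne T(p_1,\dots,p_j)]\le2\delta+16m^2j\eta.
\]
\end{lemma}

\begin{proof}
Write $P_i^{(c)}=|\psi_i^c|^2$, where $\psi_i^0$ and $\psi_i^1$ are vectors of $M$ real functions of degree at most $a$. In $\mathbb R\oplus\mathbb R^M\oplus\mathbb R^M$, put
\[
\mathbf e=(1,0,0),\qquad \psi_i=(0,\psi_i^0,\psi_i^1),\qquad
G_i=I-(\mathbf e-\psi_i)(\mathbf e-\psi_i)^{\mathsf T}.
\]
At each point of $\{0,1\}^n$, the matrix $G_i$ is the reflection exchanging the unit vectors $\mathbf e$ and $\psi_i$. Let $Z$ negate the last $M$ coordinates, and put $R_i=G_iZG_i$. Then $R_i$ is orthogonal, has entries of degree at most $4a$, and satisfies $\langle\mathbf e,R_i\mathbf e\rangle=1-2P_i$. Hence
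\begin{equation}\label{EqR}
|R_i\mathbf e-(-1)^c\mathbf e|^2=4P_i^{(1-c)}\qquad(c=0,1).
\end{equation}

Tensor the space of Theorem~\ref{ThRei} with $\mathbb C^{2M+1}$, letting $V_l$, $O_b$ and $E_c$ act on the first factor. Let $R$ be the identity on the summand for $\mathcal H_0$, and $I\otimes R_i$ on the summand for $\mathcal H_i$. Define
\[
\varphi=V_mR\cdots V_1R\,(\zeta\otimes\mathbf e),\qquad Q=|E_1\varphi|^2.
\]
The entries of $\varphi$ have degree at most $4ma$, and $1-Q=|E_0\varphi|^2$. Separating real and imaginary parts shows that $Q$ is a test of degree $4ma$.

Let $W_b=\prod_iP_i^{(b_i)}$. On families $(f_b)_b$ of vectors with entries of degree at most $4ma$, the expression
\[
\|f\|^2=\sum_b\E\bigl[W_b|f_b|^2\bigr]
\]
is a positive semidefinite form, so $\|\cdot\|$ is a seminorm. Applying a constant orthogonal projection to each $f_b$ does not increase it, since the part removed is again a sum of squares. The probability to be bounded is $\|(E_{1-T(b)}\varphi)_b\|^2$.

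Let $\zeta_{b,l}$ be the constant unit vector to which the $l$th factor $O_b$ is applied in the definition of $\zeta_b$. Telescoping gives
\[
\varphi-\zeta_b\otimes\mathbf e=\sum_{l=1}^mf_{b,l},\qquad
f_{b,l}=V_mR\cdots V_{l+1}R\,V_l\,(R-O_b)(\zeta_{b,l}\otimes\mathbf e).
\]
The factors to the left of $R-O_b$ are unitary at every point. So \eqref{EqR} gives the identity
\[
|f_{b,l}|^2=4\sum_{i=1}^j\mu_{b,l,i}\,P_i^{(1-b_i)},
\]
where the constant $\mu_{b,l,i}\in[0,1]$ is the squared length of the component of $\zeta_{b,l}$ in $\mathcal H_i$. Each $\E[W_bP_i^{(1-b_i)}]$ is nonnegative, and therefore
\[
\|(f_{b,l})_b\|^2\le4\sum_i\sum_b\E\bigl[W_bP_i^{(1-b_i)}\bigr]=8\sum_i\E[P_i(1-P_i)]\le8j\eta.
\]
By the triangle inequality, $\|(E_{1-T(b)}\varphi)_b\|\le\sqrt\delta+m\sqrt{8j\eta}$. Squaring finishes the proof.
\end{proof}

\subsection{Existence of Evaluations}

The \emph{weight} $\|\alpha\|$ of a ground formula is its number of atom occurrences, or $1$ if there are none. We cut formulae as in parallel tree contraction \cite{GMT88}, and we treat contexts as in Spira's balancing argument \cite{Spi71}.

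\begin{lemma}\label{LemCut}
Let $s\ge1$ be an integer and $\|\alpha\|\le ks$. There is a set of inner nodes of $\alpha$, called \emph{critical}, whose removal leaves at most $4k$ parts. Each part has at most $s$ atom occurrences, and is either a subformula or a context with a critical node in its hole.
\end{lemma}

\begin{proof}
Give a node with subformula $\gamma$ the rank $\rho=\lceil\|\gamma\|/s\rceil$. Call an inner node critical if both children have smaller rank. A subformula of rank $1$ contains no critical node. A noncritical node of rank at least $2$ has one child of the same rank, and its other child has rank $1$. Following the children of the same rank, we reach a critical node, and the context we pass through has fewer than $s$ atom occurrences. So the parts are as described.

A subformula of rank $\rho\ge2$ contains at most $2\rho-3$ critical nodes. This follows by induction. The only case needing comment is a critical root whose children have ranks $\rho_1,\rho_2\ge2$, and then $\rho\ge\rho_1+\rho_2-1$. So there are fewer than $2k$ critical nodes. Each part starts at the root or at a child of one of them.
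\end{proof}

\begin{theorem}\label{ThEval}
There is $\lambda=\lambda(N)=2^{O(\sqrt{\log N\log\log N})}$ such that every ground formula $\alpha$ of size at most $N$ has an $(a,N^{-\log N})$-evaluation with $30ka\le\lambda\sqrt{\|\alpha\|}$.
\end{theorem}

\begin{proof}
Let $\delta=2^{-\log^3N}$, and let $m=O(\sqrt k\log^3N)$ serve in Theorem~\ref{ThRei} for all $j\le8k$. Set
\[
a_0=1,\quad\eps_0=0,\qquad a_{i+1}=(4m+1)a_i,\quad\e_{}\mkern-2mu\relax
\]
\vspace{-2\baselineskip}
\[
\eps_{i+1}=6\delta+N^2\eps_i.
\]
We show by induction that formulae of size at most $N$ and weight at most $k^i$ have $(a_i,\eps_i)$-evaluations. For $i=0$, use the truth functions of the subformulae.

For the step, cut $\alpha$ by Lemma~\ref{LemCut} with $s=k^i$. Take an $(a_i,\eps_i)$-evaluation of each subformula part, and of $\xi\{\fff\}$ and $\xi\{\ttt\}$ for each context part $\xi$. Call their tests and bits \emph{old}. There are at most $8k$ old root bits: one bit $y$ for each subformula part, and two bits $y^0,y^1$ for each context part.

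Define a formula $T_u$ in the old root bits, for $u$ critical or at the top of a part:
\[
T_u=\begin{cases}
T_v\circ T_w&\text{if $u$ is critical, with connective $\circ$ and children $v,w$},\\
y&\text{if $u$ is the top of a subformula part},\\
y^0\vee(y^1\wedge T_{u'})&\text{if $u$ is the top of a context part with $u'$ in its hole}.
\end{cases}
\]
No bit occurs twice in $T_u$.

We now give each node $u$ a new test $P_u$ and an \emph{ideal bit} $z_u$, which is a Boolean function of old bits.
\begin{itemize}
\item If $u$ is critical, $P_u$ is given by Lemma~\ref{LemQ} for $T_u$, and $z_u$ is the value of $T_u$.
\item If $u$ lies in a subformula part, $P_u$ is its old test and $z_u$ is its old bit.
\item If $u$ lies in a context part with $u'$ in its hole, it has two old tests $P_u^{\fff}$ and $P_u^{\ttt}$. Put $P_u=(1-P_{u'})P_u^{\fff}+P_{u'}P_u^{\ttt}$. Let $z_u$ be the old bit of $u$ selected by $z_{u'}$.
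\end{itemize}
The new tests have degree $a_{i+1}$ and are correct at the leaves.

Fix a pseudo-expectation of degree at least $30ka_{i+1}$. Each estimate below involves at most $8k+15$ tests, so they fit within this degree. Put
\[
\eta=2N\eps_i,\qquad \eta'=2\delta+128m^2k\eta.
\]
By Lemma~\ref{LemComp}, two bits for the same old test differ with probability at most $2\eta$, and $\Pr[y^0>y^1]\le\eta$ for each context part.

First, $\Pr[p_u\ne z_u]\le\eta'+4\eta$ at every node. At a critical node, Lemma~\ref{LemQ} gives the bound $\eta'$. In a subformula part the bound is $2\eta$. In a context part, $p_u$ has the same law, jointly with the other bits, as the result of taking fresh bits for $P_{u'},P_u^{\fff},P_u^{\ttt}$ and letting the first select between the other two. This gives $\eta'+4\eta$.

Second, $\Pr[z_u\ne z_v\circ z_w]\le2\eta$ at every inner node. Inside a part, a failure requires one of at most two old evaluations to fail at $u$. At a critical node, it requires $y^0>y^1$ for a context part starting at one of the two children.

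So the new evaluation has error at most $3(\eta'+4\eta)+2\eta$. This is at most $\eps_{i+1}$, because $m^2k=N^{o(1)}$.

Finally, take $i=\lceil\log_k\|\alpha\|\rceil\le1+\sqrt{\log N/\log\log N}$. Then $\eps_i\le6i\delta N^{2i}\le N^{-\log N}$, and
\[
30ka_i\le30k\sqrt{k\|\alpha\|}\,\bigl(O(\log^3N)\bigr)^i=2^{O(\sqrt{\log N\log\log N})}\sqrt{\|\alpha\|}.\qedhere
\]
\end{proof}

\section{Lower Bounds}\label{SectLow}

Put $\eps=N^{-\log N}$. For each ground formula $\gamma$ of size at most $N$, fix an evaluation given by Theorem~\ref{ThEval}, with root test $P_\gamma$ and root bit $p_\gamma$. Under a pseudo-expectation of degree at least $\lambda\sqrt{\|\gamma\|}$, write
\[
\fail(\gamma)=\E[1-P_\gamma].
\]

\subsection{Frege Derivations}

\begin{lemma}\label{LemRule}
Take $(a,\eps)$-evaluations of the formulae of a ground instance of a rule, each of size at most $N$. In degree at least $30ka$, the probability that all its hypotheses have root bit $1$ and its conclusion has root bit $0$ is $O(N\eps)$.
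\end{lemma}

\begin{proof}
Consider the boundedly many bits at the nodes of the rule itself. They respect its connectives except with probability $O(\eps)$. By Lemma~\ref{LemComp}, except with probability $O(N\eps)$, leaves of the rule with the same literal have equal bits, and leaves with dual literals have opposite bits. Outside these events, the bits are the truth values under one assignment to the variables of the rule, and the rule is sound.
\end{proof}

Summing errors along a dag could make them grow exponentially. We avoid this by the device that Kraj\'i\v cek uses to make Frege proofs tree-like \cite{Kra95}.

\begin{lemma}\label{LemSound}
Let $\gamma_1,\dots,\gamma_l$ be a ground derivation of size $S\le N$. In degree at least $\lambda\sqrt S$,
\[
\fail(\gamma_l)\le\sum_{\gamma_i\text{ a premiss}}\fail(\gamma_i)+N^3\eps.
\]
\end{lemma}

\begin{proof}
Evaluate $(\cdots(\gamma_1\wedge\gamma_2)\wedge\cdots)\wedge\gamma_l$. Let $p_i$ be the bit of $\gamma_i$ in this evaluation, let $g_i$ be that of the conjunction of the first $i$ lines, and put $g_0=1$. For any three bits, $\Pr[p>p'']\le\Pr[p>p']+\Pr[p'>p'']$. Hence $\Pr[g_i>p_j]\le N\eps$ for $j\le i$, and
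\[
\Pr[p_l=0]\le\eps+\sum_{i=1}^l\Pr[g_{i-1}>g_i]\le(l+1)\eps+\sum_{i=1}^l\Pr[g_{i-1}>p_i].
\]
If $\gamma_i$ follows by a rule, Lemma~\ref{LemRule} gives $\Pr[g_{i-1}>p_i]=O(N\eps)$. If it is a premiss, this probability is at most $\Pr[p_i=0]$. By Lemma~\ref{LemComp}, $\Pr[p_i=0]$ is within $2N\eps$ of $\fail(\gamma_i)$. The errors add up to $O(N^2\eps)$.
\end{proof}

\begin{lemma}\label{LemModel}
Under a pseudo-model of a 3-CNF $F$, we have $\fail(C)\le2\eps$ for each clause $C$, and $\fail(\bar F)\ge1-N\eps$, whenever these quantities are defined. Moreover, $\fail(\fff)=1$.
\end{lemma}

\begin{proof}
The leaf bits of a clause are all $0$ with probability $0$, and a clause has at most two connectives. In the same way, the dual of a clause has bit $1$ with probability at most $\eps$ times its number of connectives. At the remaining nodes of $\bar F$, use $\Pr[p_u=1]\le\Pr[p_v=1]+\Pr[p_w=1]+\eps$.
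\end{proof}

\subsection{Conditioning}

We can fix the value of a formula $\beta$ at a cost of $\lambda\sqrt{|\beta|}$ in degree, by the reweighting of pseudo-expectations used in \cite{BKS14}. For $b\in\{0,1\}^t$, let $\beta[b]$ be the result of replacing each $A_j$ by the unit with value $b_j$.

\begin{lemma}\label{LemCond}
Let $\beta_1,\dots,\beta_t$ have size at most $N$, the variables of $\beta_j$ being atoms or among $A_1,\dots,A_{j-1}$. Let $D_0\ge\lambda\sqrt{|\beta_j|}$ for all $j$, and let $\E$ have degree at least $D_0+\lambda\sum_j\sqrt{|\beta_j|}$. There are a probability distribution $(w_b)$ on $\{0,1\}^t$ and, for $w_b>0$, pseudo-expectations $\E_b$ of degree $D_0$, such that:
\begin{enumerate}
\item $\E[P]=\sum_bw_b\E_b[P]$ for every test $P$ of degree $D_0$;
\item $\sum_bw_b\Pr_b[p_{\beta_j[b]}\ne b_j]\le4N\eps$ for every $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a string $b$ of length $l\le t$, put
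\[
W_b=\prod_{j\le l}P_{\beta_j[b]}^{(b_j)},\qquad w_b=\E[W_b],\qquad\E_b[f]=\E[W_bf]/w_b\quad\text{if }w_b>0.
\]
Each $W_b$ is a sum of squares of functions of degree at most $\lambda\sum_j\sqrt{|\beta_j|}$. So $\E_b$ is a pseudo-expectation of degree $D_0$. If $w_b=0$ and $P$ is a test of degree $D_0$, then $\E[W_bP]=0$, since $\E[W_bP]$ and $\E[W_b(1-P)]$ are both nonnegative. The identity $W_{b0}+W_{b1}=W_b$ now gives (1).

For (2), sum over $b_t,\dots,b_j$ in this order. What remains is
\[
\sum_{b\in\{0,1\}^{j-1}}w_b\,\E_b\bigl[2P_{\beta_j[b]}(1-P_{\beta_j[b]})\bigr].
\]
Lemma~\ref{LemComp} applies to each $\E_b$ separately, and bounds this sum by $4N\eps$.
\end{proof}

\subsection{Extension}

\begin{lemma}\label{LemExt}
Let a 3-CNF have a pseudo-model of degree $D$, and an extended refutation of size $S\le N/2$ with definitions $\beta_1,\dots,\beta_t$. Then
\[
D<\lambda\Bigl(\sqrt{2S}+\sum_j\sqrt{|\beta_j|}\Bigr).
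\]
\end{lemma}

\begin{proof}
Suppose not. Replace by $\fff$ every variable that is neither an atom nor an extension variable, and apply Lemma~\ref{LemCond} with $D_0=\lambda\sqrt{2S}$. Let $\gamma_{j,b}$ be $\beta_j[b]$ if $b_j=1$, and its dual otherwise. By part (2) and Lemma~\ref{LemComp},
\[
\sum_bw_b\fail_b(\gamma_{j,b})\le6N\eps.
\]

Replace the extension variables by the units given by $b$. The $j$th extension premiss then follows from $\gamma_{j,b}$ by one of two sound rules. We obtain a ground derivation of size at most $2S$ from the clauses and the formulae $\gamma_{j,b}$. Its last line $\gamma$ is $\fff$ or $\bar F$, whatever $b$ is.

Apply Lemma~\ref{LemSound} under each $\E_b$ and take the average. By part (1) of Lemma~\ref{LemCond} and by Lemma~\ref{LemModel},
\[
1-N\eps\le\fail(\gamma)\le N\cdot6N\eps+N^3\eps,
\]
which is false for large $N$.
\end{proof}

In the three theorems of this section, $D$ is sufficiently large and
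\[
N=2D^4,\qquad\Lambda=3\lambda(N)\,(1+\log D)=2^{O(\sqrt{\log D\log\log D})}.
\]

\begin{theorem}\label{ThExt}
Let $F$ be a 3-CNF with a pseudo-model of degree $D$. If an extended refutation of $F$ has size $S$, uses $t$ extension variables and has depth at most $d$, then
\[
S\ge\frac{(D/\Lambda)^2}{t+1}\qquad\text{and}\qquad S\ge(D/\Lambda)^{\theta_d}.
\]
\end{theorem}

\begin{proof}
We may assume $S\le D^2$. Since $\sum_j|\beta_j|\le S$, Lemma~\ref{LemExt} and the Cauchy--Schwarz inequality give
\[
D<\lambda(\sqrt{2S}+\sqrt{tS})\le\lambda\sqrt{3(t+1)S}.
\]
This is the first bound.

For the second, we expand the short definitions and keep the long ones. Put
\begin{equation}\label{EqPar}
\kappa=S^{1/2^{d+1}},\qquad s_i=\kappa^{2^i},\qquad r_i=s_1\cdots s_i=\kappa^{2^{i+1}-2}.
\end{equation}
Then $r_0=1$, $r_{i-1}/s_i=\kappa^{-2}$ and $Sr_d=(S/\kappa)^2$.

Call an extension variable of depth $i$ \emph{light} if its definition has size at most $s_i$. Replace all light variables by their definitions, recursively. Their extension premisses become instances of $(\bar B\vee B)\wedge(\bar B\vee B)$, which we add as an axiom. By induction, a variable of depth at most $i$ becomes a formula of size at most $r_i$. So the new refutation has size at most $(S/\kappa)^2\le N/2$.

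A remaining variable of depth $i$ had a definition $\beta$ with $|\beta|>s_i$. Its new definition $\beta'$ satisfies
\[
\sqrt{|\beta'|}\le\sqrt{|\beta|\,r_{i-1}}\le|\beta|\sqrt{r_{i-1}/s_i}=|\beta|/\kappa.
\]
Lemma~\ref{LemExt} now gives $D<3\lambda S/\kappa=3\lambda S^{1/\theta_d}$.
\end{proof}

\subsection{Substitution}

A line may be reused under many substitutions, and expanding all these uses gives too many definitions for Lemma~\ref{LemExt}. Instead, we condition separately at each substitution step, so that only nested steps add to the cost in degree.

\begin{theorem}\label{ThSub}
Let $F$ be a 3-CNF with a pseudo-model of degree $D$, and let $d\le\log D$. Every substitution refutation of $F$ of depth at most $d$ has size $S\ge(D/\Lambda)^{\theta_d}$.
\end{theorem}

\begin{proof}
Assume $S\le D^2$ and use the notation \eqref{EqPar}. Call a substitution \emph{$i$-small} if it maps every variable of the refutation, atoms included, to a ground formula of size at most $r_i$. Put
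\[
D_i=(d-i+1)\lambda S/\kappa,\qquad e_d=0,\qquad e_i=N(e_{i+1}+N^3\eps).
\]

\emph{Claim.} Let $\alpha$ be the conclusion of a substitution step, of depth at most $d-i$, and let $\tau$ be $i$-small. Then $\fail(\alpha\tau)\le e_i$ under every pseudo-expectation of degree at least $D_i$.

We use downward induction on $i$. For $i=d$ there is no such line. Let $i<d$, and let $\alpha=\alpha'\sigma$ be inferred from $\alpha'$. Trace the inferences leading to $\alpha'$ backwards, stopping at conclusions of substitution steps. This gives a Frege derivation $\Upsilon$ of $\alpha'$, of size at most $S$. Since $\alpha'$ depends on no clause, all premisses of $\Upsilon$ are such conclusions, of depth at most $d-i-1$.

Call a variable $A$ of $\alpha'$ \emph{heavy} if $|A\sigma|>s_{i+1}$. The sizes $|A\sigma|$, over the variables of $\alpha'$, add up to at most $|\alpha|\le S$. Hence
\[
\sum_{A\text{ heavy}}\sqrt{|A\sigma\tau|}\le\sum_{A\text{ heavy}}|A\sigma|\sqrt{r_i/s_{i+1}}\le S/\kappa.
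\]
Apply Lemma~\ref{LemCond} to these ground formulae $A\sigma\tau$. The resulting pseudo-expectations $\E_b$ have degree $D_{i+1}\ge\lambda S/\kappa$.

Let $\tau_b$ map each heavy $A$ to the unit with value $b_A$, each other variable $A$ of $\alpha'$ to $A\sigma\tau$, and all remaining variables to $\fff$. Then $\tau_b$ is $(i+1)$-small, and $\Upsilon\tau_b$ has size at most $(S/\kappa)^2$. The induction hypothesis and Lemma~\ref{LemSound} give
\[
\fail_b(\alpha'\tau_b)\le Se_{i+1}+N^3\eps.
\]

Compare $\alpha'\tau_b$ with $\alpha\tau=\alpha'\sigma\tau$ by Lemma~\ref{LemComp}, along the nodes of $\alpha'$. A leaf carrying a heavy $A$, or its negation, contributes at most $\Pr_b[p_{A\sigma\tau}\ne b_A]+4N\eps$. Any other leaf contributes at most $2N\eps$. Averaging over $b$ and using both parts of Lemma~\ref{LemCond}, we get
\[
\fail(\alpha\tau)\le Se_{i+1}+N^3\eps+8SN\eps+2S\eps\le e_i.
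\]
This proves the claim.

Suppose now that $D\ge D_0$. Let $\tau$ fix the atoms and map the other variables to $\fff$. Apply $\tau$ to the whole refutation, and regard the conclusions of substitution steps as premisses. Under the pseudo-model, the claim and Lemmas~\ref{LemSound} and~\ref{LemModel} give
\[
1-N\eps\le S(e_0+2\eps)+N^3\eps\le N^{d+6}\eps.
\]
This is false, because $\eps=N^{-\log N}$ and $d\le(\log N)/4$. So $D<D_0\le\Lambda S^{1/\theta_d}$.
\end{proof}

\subsection{The Calculus of Structures}

A proof in $\SKS$ is a chain of formulae starting from $\ttt$, and its size is the sum of their sizes. We use three facts from \cite[Section~2]{BG09}.
\begin{enumerate}
\item Each step either applies one of finitely many sound rules inside a context, or is an equality modulo associativity, commutativity and the unit laws.
\item An equality splits into polynomially many applications of single equations. The intermediate formulae have the same atom occurrences, and are no larger than the larger side.
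\item Each step changes the number of literal occurrences by at most $2$.
\end{enumerate}

\begin{theorem}\label{ThSKS}
If a 3-CNF $F$ has a pseudo-model of degree $D$, then every $\SKS$ proof of $\bar F$ has size at least $(D/\Lambda)^4/4$.
\end{theorem}

\begin{proof}
We may assume that the size is at most $N$. Replace the variables not in $F$ by units, and split the equalities. Suppose that all lines have weight at most $(D/\lambda)^2$. At a step from $\xi\{\gamma\}$ to $\xi\{\gamma'\}$, apply Lemma~\ref{LemRule} in the hole and Lemma~\ref{LemComp} along the context. This shows that $\fail$ increases by $O(N\eps)$. There are $N^{O(1)}$ steps and $\fail(\ttt)=0$, which contradicts Lemma~\ref{LemModel}.

So some line of the original proof has $L>(D/\lambda)^2$ literal occurrences. The lines before it have at least $L-2$, $L-4$, \dots, and the size is at least $L^2/4$.
\end{proof}

\begin{remark}
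The last squaring is due to the atomic rules of $\SKS$ and to the rewriting of a whole line at each step. It does not carry over to Frege systems.
\end{remark}

\begin{corollary}\label{CorLow}
The following lower bounds on size hold for $H_h$, and with probability $1-o(1)$ for a random 3-CNF of any constant density:
\begin{enumerate}
\item $n^{2-o(1)}/(t+1)$ for refutations with $t$ extension variables, uniformly in $t$;
\item $n^{\theta_d-o(1)}$ for extended or substitution refutations of any fixed depth $d$;
\item $n^{4-o(1)}$ for $\SKS$ proofs of the dual tautology.
\end{enumerate}
\end{corollary}

\begin{proof}
Theorem~\ref{ThSch} and Lemma~\ref{LemCube} give $D/\Lambda=n^{1-o(1)}$.
\end{proof}

\section{Matching Upper Bounds}\label{SectUp}

Adding the equations of $H_h$ in pairs produces $H_{h-1}$. All our refutations iterate this step, and differ only in when they abbreviate. We write $\alpha\oplus\beta$ for $(\alpha\wedge\bar\beta)\vee(\bar\alpha\wedge\beta)$, and $\alpha\to\beta$ for $\bar\alpha\vee\beta$.

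\begin{lemma}\label{LemHalf}
For $0\le g<h$ there is a substitution $\sigma$, mapping the atoms of $H_g$ to formulae of size $4^{h-g}$ in the atoms of $H_h$, such that:
\begin{enumerate}
\item one derivation of size $O(h2^{2h-g})$ from the clauses of $H_h$ contains $C\sigma$ for all clauses $C$ of $H_g$;
\item $H_h\to H_g\sigma$ has a Frege proof of size $h^{O(1)}2^{2h-g}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $g=h-1$, let $\sigma$ be
\[
x_{u,i}\mapsto x_{0u,i+1}\oplus x_{1u,i+1},\qquad c_{u,i}\mapsto c_{0u,i+1}\oplus c_{1u,i+1}.
\]
Each equation at $u$ becomes a sum of at most four equations at $0u$ and $1u$. For the equation $c_{u,0}=0$, this uses that $x_{0u,1}$ and $x_{1u,1}$ are the same atom. By implicational completeness, each $C\sigma$ has a derivation of bounded size, which gives (1).

The same derivations give proofs of $(K_{0u}\wedge K_{1u})\to K_u\sigma$ of size $h^{O(1)}$. We combine these along the bracketing of $H_{h-1}$, passing from $A\to B$ and $A'\to B'$ to $(A\wedge A')\to(B\wedge B')$. Each level of the tree costs $O(h2^h)$, which gives (2).

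For general $g$, compose the steps from $H_j$ to $H_{j-1}$ for $j=h,\dots,g+1$. The $j$th is written out with formulae of size $4^{h-j}$ in place of its atoms, and $\sum_{j>g}2^j4^{h-j}\le2^{2h-g}$.
\end{proof}

\begin{theorem}\label{ThUp}
For $0\le t\le n$ and $d\ge0$, the 3-CNF $H_h$ has:
\begin{enumerate}
\item a refutation with at most $t$ extension variables, of size $O(n^2/(t+1))$;
\item an extended refutation of depth at most $d$, of size $O((d+1)n^{\theta_d})$;
\item a refutation with at most $d$ substitution steps, of size $(d+1)n^{\theta_d}\log^{O(1)}n$.
\end{enumerate}
\end{theorem}

\begin{proof}
After the derivation of Lemma~\ref{LemHalf}(1), we can name the image of each atom of $H_g$ by an extension variable, and derive a copy of $H_g$ in these variables. This takes $O((g+1)2^g)$ variables and size $O(h2^{2h-g})$. The two clauses of $H_0$ contradict each other, so no naming is needed when $g=0$.

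For (1), pass to $H_g$ in one phase, and then descend one level at a time, naming after each phase but the last. This uses at most $cg2^g$ variables, for a constant $c$, and has size $O(h2^{2h-g})$. Choose the largest $g<h$ with $cg2^g\le t$. Then $2^g=\Omega((t+1)/h)$, and the size is $O(h^24^h/(t+1))$.

For (2), put
\[
\ell=\Bigl\lceil\frac h{2^{d+1}-1}\Bigr\rceil,\qquad g_i=\max\{0,\,h-(2^i-1)\ell\}.
\]
Then $g_0=h$, $g_{d+1}=0$ and $2g_{i-1}-g_i\le h+\ell$. Descend through these levels in at most $d+1$ phases, naming after each but the last. Every phase has size $O(h2^{h+\ell})=O(n^{\theta_d})$.

For (3), use the same phases in reverse order. Lemma~\ref{LemHalf}(2) gives a Frege proof of $\bar H_{g_i}$ for the least positive $g_i$. From $\bar H_{g_i}$, one substitution step gives $\bar H_{g_i}\sigma$, and Lemma~\ref{LemHalf}(2) then gives $\bar H_{g_{i-1}}$. Every phase has size $h^{O(1)}2^{h+\ell}$.
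\end{proof}

\begin{corollary}
On the family $H_h$:
\begin{enumerate}
\item for every fixed $d$, refutations with $d+1$ substitution steps are polynomially shorter than all extended and all substitution refutations of depth $d$, and so are extended refutations of depth $d+1$;
\item size $n^{4/3+o(1)}$ is reached with one substitution step, whereas extension needs $n^{2/3-o(1)}$ variables to reach it;
\item size $n\log^{O(1)}n$ is reached with $\lceil\log\log n\rceil$ substitution steps, whereas extension needs $n^{1-o(1)}$ variables to reach it, and either rule needs depth $(\frac12-o(1))\log\log n$.
\end{enumerate}
\end{corollary}

\begin{proof}
Compare Corollary~\ref{CorLow} with Theorem~\ref{ThUp}. For the last claim, Theorems~\ref{ThExt} and~\ref{ThSub} give $(\theta_d-1)\log n=O(\sqrt{\log n\log\log n})$.
\end{proof}

\section{Open Problems}\label{SectOpen}

Each of the following marks a limit of our method.

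\subsection{Superquadratic Bounds for Frege Systems}
An unsatisfiable CNF has no pseudo-model of degree $n$, and parity has formulae of size $O(n^2)$. A superquadratic bound would need truth values for formulae that read all the variables.

\subsection{Parity as a Connective}
If $\oplus$ is primitive, the images in Lemma~\ref{LemHalf} have size $2^{h-g}$, and $H_h$ has Frege refutations of size $O(n\log n)$. So a change of language can cost an almost quadratic factor, even on 3-CNFs. Do random 3-CNFs need size $n^{1+\Omega(1)}$ in every language?

\subsection{Unrestricted Extension}
Our bounds become trivial when $t$ is close to $n$ and $d$ exceeds $\log\log n$. Is there a family of 3-CNFs whose extended refutations are all of superlinear size?

\subsection{Pigeonhole Tautologies}
Bruscoli and Guglielmi ask whether the relational pigeonhole principle has polynomial proofs in the analytic system $\KS$. Das \cite{Das14} gave quasipolynomial ones. The principle has sum-of-squares refutations of low degree, so our method says nothing about this question.

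\section{Conclusion}

Quantum algorithms for formula evaluation provide truth values that respect every connective under every pseudo-expectation of degree a little above the square root of the size. Since they survive conditioning, they also apply to proofs that name formulae or reuse theorems.

As a result, almost all sparse 3-CNFs need refutations of superlinear size with $n^{1-\Omega(1)}$ extension variables, or with any fixed nesting depth of extension or substitution. For parity constraints on the hypercube, the exponents obtained are exact.

\end{document}
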